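\documentclass[11pt,oneside]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\ex}{\mathbf e}
\newcommand{\La}{\Lambda}
\newcommand{\Or}{\mathrm O}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{\textsc{Singular Weight Forms and Unimodular Lattices}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the holomorphic modular forms of singular weight for all even unimodular lattices of signature $(n,2)$ with $n>2$. They correspond to elliptic modular forms of the same weight, and every cuspidal eigenform gives an analogue of the denominator function of the fake monster Lie algebra. For arbitrary level we prove that non-zero forms of singular weight do not exist when $n\geq 7$ is odd. For even $n\geq 6$ we prove that a non-square discriminant forces their boundary values to be sums of Eisenstein series and forms with complex multiplication.
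\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

A non-constant holomorphic modular form for an orthogonal group of signature $(n,2)$, with $n>2$, has weight at least $k=\frac n2-1$. This is the {\em singular weight}, and the Fourier coefficients of a form of this weight are supported on isotropic vectors \cite{Res,Bor95,Bun}. The best known example is the denominator function of the fake monster Lie algebra. To describe it let $W$ be the reflection group of the even unimodular lattice of signature $(25,1)$, let $\lambda_0$ be a Weyl vector in the closed positive cone, and let $\Delta=\eta^{24}$. Borcherds proved \cite{Bor95} that
\begin{gather}\label{eqn:phi12}
\Phi_{12}(Z)=\sum_{w\in W}\det(w)\,\Delta\big(-(w\lambda_0,Z)\big)
\end{gather}
is a modular form of weight $12$ and character $\det$ for the even unimodular lattice of signature $(26,2)$.

For symplectic groups the forms of very small weight are understood. Singular Siegel modular forms are theta series by the work of Freitag \cite{Fre}, and so are elliptic modular forms of weight $\frac12$ by the theorem of Serre and Stark \cite{SS}. For orthogonal groups of large rank no such description has been available, even in level one.

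There are two known constructions. The first is the additive lift of an invariant of a Weil representation \cite{Bor95,Bor98}. Kiefer \cite{Kie} has studied the extent to which it accounts for the forms that restrict to Eisenstein series on the boundary. For a unimodular lattice it gives a single form. The second is the multiplicative lift, and there has been much work on classifying the Borcherds products of singular weight (see \cite{Sch06,Sch17,SWW}). Scheithauer \cite{Sch17} proved that $\Phi_{12}$ is the only one on a unimodular lattice. To our knowledge no further singular weight forms on unimodular lattices were known.

In this article we show that there are many more, and we find all of them. Let $L$ be even unimodular of signature $(2k+2,2)$, where $k$ is a positive multiple of $4$. We prove that
\begin{gather}\label{eqn:dims}
\dim M_k(\Or^+(L),1)=\dim M_k(\SL_2(\ZZ)),\qquad
\dim M_k(\Or^+(L),\det)=\dim S_k(\SL_2(\ZZ)).
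\end{gather}
The forms attached to a cuspidal eigenform $f$ of weight $k$ have the shape
\begin{gather}\label{eqn:shape}
\sum_{\lambda}\varphi(\lambda^\perp/\ZZ\lambda)\,f\big(-(\lambda,Z)\big).
\end{gather}
Here $\lambda$ runs over the primitive isotropic vectors in the closed positive cone of the even unimodular lattice of signature $(2k+1,1)$, and $\varphi$ is a function on oriented definite even unimodular lattices of rank $2k$ whose Hecke eigenvalues are prescribed by $f$. So the sum (\ref{eqn:phi12}) is the first member of an infinite family. The result is new already in signature $(26,2)$, where it provides a form with trivial character that is not an additive lift.

Our main result, Theorem \ref{thm:main}, states that the series (\ref{eqn:shape}) are modular, and that together with the additive lift they span. Its proof makes no use of the trace formula. The formulas (\ref{eqn:dims}) follow (Corollary \ref{cor:dims}) by counting the functions $\varphi$, and for this we quote the multiplicity formula of Arthur \cite{Art} and Ta\"ibi \cite{Tai}. In rank $24$ these functions are familiar from the work of Borcherds--Freitag--Weissauer \cite{BFW}, Nebe--Venkov \cite{NV}, Ikeda \cite{Ike} and Chenevier--Lannes \cite{CL}.

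We also treat arbitrary congruence subgroups (Theorem \ref{thm:level}). For odd $n\geq7$ the answer is again complete, as every form of singular weight vanishes. For even $n$ we obtain restrictions on the boundary values, but we do not claim a classification beyond the unimodular case.

The method is to regard each Fourier--Jacobi coefficient as an invariant of a finite Weil representation, and to examine it one prime at a time. This approach to Jacobi forms of small weight is due to Skoruppa \cite{Sko}; see also \S3.3 of \cite{CDH} for the decomposition into prime power parts. In our situation the invariance in index $p$ becomes a three-term recursion for averages over Kneser neighbours, and this determines all the Hecke eigenvalues at $p$. Conversely, for those eigenvalues an explicit average over Lagrangian subgroups gives invariance in index $p^r$ for every $r$. Modularity then follows as in the lifts of Maass, Gritsenko and Borcherds (cf. \cite{Bor95}).

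We set up Fourier expansions, lattices and Hecke operators in \S\ref{sec:omf}. The results are stated at the start of \S\ref{sec:sing}. The local computations occupy \S\S\ref{sec:weil}--\ref{sec:lag}, and the two theorems are proved in \S\ref{sec:proof} and \S\ref{sec:level}.

\section{Orthogonal Modular Forms}\label{sec:omf}

\subsection{Fourier Expansions}\label{sec:fourier}

Let $(V,Q)$ be a rational quadratic space of signature $(n,2)$ with $n\geq5$. Set $(x,y):=Q(x+y)-Q(x)-Q(y)$ and $k:=\frac n2-1$, and write $\ex(x):=e^{2\pi ix}$ and $q:=\ex(\tau)$. By Meyer's theorem there are orthogonal decompositions
\begin{gather*}
V=(\QQ u+\QQ u^*)\oplus V_1,\qquad V_1=(\QQ\rho+\QQ\rho^*)\oplus V_0,
\end{gather*}
where $u,u^*,\rho,\rho^*$ are isotropic, $(u,u^*)=(\rho,\rho^*)=-1$, and $V_0$ is positive definite of dimension $2k$. For a lattice $\La$ in $V_0$ set $K^\La:=\ZZ\rho+\ZZ\rho^*+\La$ and $L^\La:=\ZZ u+\ZZ u^*+K^\La$. We use the same notation over $\ZZ_p$. For $w$ isotropic and $x\perp w$ the {\em Eichler transformation}
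\begin{gather*}
E(w,x)y:=y+(y,x)w-(y,w)x-Q(x)(y,w)w
\end{gather*}
is an isometry which depends additively on $x$. For $x\in V_0$ set
$v(x):=E(\rho,x)\rho^*=\rho^*+x+Q(x)\rho$.

The {\em positive cone} $C$ is the component of $\{Q<0\}\subset V_1\otimes\RR$ containing $\rho+\rho^*$. Let $\mathcal D$ be the set of non-zero multiples of the vectors $u^*+Z+Q(Z)u$, where $Z\in V_1\otimes\CC$ and $\Im(Z)\in C$. A superscript $+$ on an orthogonal group denotes the subgroup preserving $\mathcal D$, or $C$. For integral $k$, a {\em modular form} of weight $k$ and character $\chi$ for an arithmetic group $\Gamma<\Or^+(V)$ is a holomorphic function $F$ on $\mathcal D$, homogeneous of degree $-k$, with $F\circ\gamma=\chi(\gamma)F$ for $\gamma\in\Gamma$. These comprise the space $M_k(\Gamma,\chi)$. We write $F(Z)$ for $F(u^*+Z+Q(Z)u)$. For half-integral $k$, a modular form for $\Gamma$ is a holomorphic function $F(Z)$ such that some power $F^j$ is a modular form of integral weight $jk$ for $\Gamma$. Thus any multiplier system of finite order is allowed.

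Since $k$ is the singular weight we have
\begin{gather}\label{eqn:fourier}
F(Z)=\sum_{\lambda\in V_1\cap\overline C,\ Q(\lambda)=0}a(\lambda)\,\ex(-(\lambda,Z))
\end{gather}
(see \cite{Res}, \S3 of \cite{Bor95}, and \cite{Bun}). Taking $Z=\tau\rho^*+\zeta+\sigma\rho$ with $\zeta\in V_0\otimes\CC$ we obtain the {\em Fourier--Jacobi expansion} $F=\sum_{m\geq0}\phi_m(\tau,\zeta)\ex(m\sigma)$. Here $\phi_0=\sum_j a(j\rho)q^j$, and
\begin{gather}\label{eqn:fj}
\phi_m(\tau,\zeta)=\sum_{x\in V_0}a(mv(x))\,q^{mQ(x)}\,\ex(-m(x,\zeta))\qquad(m>0).
\end{gather}

Embed $\GL_2$ in $\SO(V)$ by letting it act in the standard way on the basis $(\rho,u^*)$, dually on $(\rho^*,u)$, and trivially on $V_0$. The {\em boundary value}
\begin{gather*}
\Phi F(\sigma):=\lim_{\tau\to i\infty}F(Z)=\sum_{m\geq0}a(m\rho^*)\,\ex(m\sigma)
\end{gather*}
satisfies
\begin{gather}\label{eqn:bdry}
\Phi(F\circ\gamma)(\sigma)=(c\sigma+d)^{-k}\,\Phi F(\gamma\sigma)
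\qquad\text{for }\gamma=\left(\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right)\in\GL_2^+(\QQ),
\end{gather}
so it is a holomorphic elliptic modular form of weight $k$. Exchanging $\rho$ and $\rho^*$ gives a second copy of $\SL_2$, which we call the {\em Jacobi copy}. It acts on each $\phi_m$ by the usual action on Jacobi forms of weight $k$ and index $mQ$, and it contains $E(u^*,\rho)$ as a lower triangular element of $\SL_2(\ZZ)$.

We will use the following classical fact twice.

\begin{lem}\label{lem:hecke}
Let $f$ be a holomorphic modular form of positive integral weight for $\Gamma(N)<\SL_2(\ZZ)$, and let $p\nmid N$ be prime. If the coefficient of $q^m$ in $f$ vanishes whenever $m$ is a $p$-adic unit, then $f=0$.
\end{lem}
\begin{proof}
The stabilizer of $f$ in $\SL_2(\RR)$ is closed, and it contains $\Gamma(N)$ and the translation by $N/p$. So it contains an element with the non-integral trace $2+N^2/p$, and $\Gamma(N)$ has infinite index in it. Hence it is not discrete. Its Lie algebra is normalized by $\Gamma(N)$, so it is all of $\SL_2(\RR)$, and $f=0$.
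\end{proof}

\subsection{Isotropic Vectors}\label{sec:iso}

Let $R$ be $\ZZ$ or $\ZZ_p$, and let $\La$ be an even unimodular $R$-lattice in $V_0\otimes R$. For $x\in V_0\otimes R$ let $h(x)$ be the least positive integer $h$ with $hx\in\La$ and $hQ(x)\in R$, and define
\begin{gather}\label{eqn:Lx}
\La_x:=\{\mu-sx\mid \mu\in\La,\ s\in R,\ (x,\mu)-sQ(x)\in R\}.
\end{gather}
Both definitions are compatible with completion. Let $A(t)$ be the isometry that multiplies $\rho^*$ by $t$ and $\rho$ by $t^{-1}$, and fixes $u$, $u^*$ and $V_0$. It is the element $\diag(t^{-1},1)$ of $\GL_2$.

\begin{lem}\label{lem:iwasawa}
The lattice $\La_x$ is even unimodular, and $\La_x$ and $h(x)$ depend only on $x$ modulo $\La$. For some $y\in V_0\otimes R$ we have
\begin{gather*}
E(\rho,x)^{-1}K^\La=E(\rho^*,y)A(h(x))K^{\La_x}.
\end{gather*}
\end{lem}
\begin{proof}
The lattice $K':=E(\rho,x)^{-1}K^\La$ depends only on $x$ modulo $\La$. For $\mu\in V_0\otimes R$ and a scalar $s$ we have
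\begin{gather*}
E(\rho,x)(\mu-sx+s\rho^*)=s\rho^*+\mu+\big((x,\mu)-sQ(x)\big)\rho.
\end{gather*}
So $h\rho^*$ is primitive in $K'$ for $h=h(x)$, and $\La_x$ is the projection of $K'\cap\rho^{*\perp}$ to $V_0\otimes R$. As $K'$ is even unimodular it contains an isotropic $w$ with $(w,h\rho^*)=-1$. Then $hw=E(\rho^*,y)\rho$ for some $y$. The isometry $g=E(\rho^*,y)A(h)$ sends $\rho$ and $\rho^*$ to $w$ and $h\rho^*$, so $g^{-1}K'=K^{\La'}$ for an even unimodular $\La'$. Since $g$ acts trivially on $\rho^{*\perp}$ modulo the line through $\rho^*$, we have $\La'=\La_x$.
\end{proof}

For the rest of \S\ref{sec:omf} we are in the {\em unimodular case}. By this we mean that the set $\cL$ of even unimodular $\ZZ$-lattices in $V_0$ is non-empty, so that $4\mid k$. Fix $\La_0\in\cL$ and set $K:=K^{\La_0}$ and $L:=L^{\La_0}$. For $\chi\in\{1,\det\}$ let $\cA^\chi$ be the finite-dimensional space of functions $\varphi:\cL\to\CC$ with $\varphi(s\La)=\chi(s)\varphi(\La)$ for $s\in\Or(V_0)$.

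Let $P$ be the set of primitive isotropic vectors in $K\cap\overline C$. Call $\gamma\in\SO^+(V_1)$ a {\em frame} for $\La\in\cL$ if $\gamma K^\La=K$. The next lemma is the usual correspondence between isotropic vectors and definite lattices, with attention to orientations.

\begin{lem}\label{lem:frames}
Every $\La\in\cL$ has a frame. Every element of $P$ equals $\gamma\rho^*$ for some frame $\gamma$, and equals $\gamma'\rho$ for some frame $\gamma'$. The rule $\varphi[\gamma\rho^*]:=\varphi(\La)$, for $\gamma$ a frame for $\La$, identifies $\cA^\chi$ with the space of functions on $P$ that transform by $\chi$ under $\Or^+(K)$. Moreover, for such $\gamma$ and any $x\in V_0$,
\begin{gather}\label{eqn:vx}
h(x)\,\gamma v(x)\in P\qquad\text{and}\qquad\varphi[h(x)\,\gamma v(x)]=\varphi(\La_x).
\end{gather}
\end{lem}
\begin{proof}
The indefinite even unimodular lattices $K^\La$ and $K$ are isometric. An isometry becomes a frame after composing, if necessary, with $-1$ and with the reflection exchanging $\rho$ and $\rho^*$. Any $\lambda\in P$ belongs to a hyperbolic pair in $K$. By Witt's theorem an isometry of $V_1$ maps $(\rho,\rho^*)$ to this pair, in either order, and a reflection of $V_0$ corrects its determinant. This gives the second claim.

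Let $\gamma_i$ be a frame for $\La_i$, for $i=1,2$. If $\gamma_1\rho^*=g\gamma_2\rho^*$ with $g\in\Or^+(K)$, then $\gamma_1^{-1}g\gamma_2$ induces an isometry $s$ of $V_0=\rho^{*\perp}/\QQ\rho^*$ with $s\La_2=\La_1$ and $\det s=\det g$. Conversely such an $s$ yields $g=\gamma_1s\gamma_2^{-1}$. This gives the third claim. Finally $\gamma E(\rho,x)E(\rho^*,y)A(h(x))$ is a frame for $\La_x$ by Lemma \ref{lem:iwasawa}, and it maps $\rho^*$ to $h(x)\gamma v(x)$.
\end{proof}

\subsection{Hecke Operators}\label{sec:heckeops}

Let $\cL_p$ be the set of even unimodular $\ZZ_p$-lattices in $V_0\otimes\QQ_p$. Say that $\La'$ is a {\em $j$-neighbour} of $\La$ if there are orthogonal decompositions
\begin{gather}\label{eqn:nbr}
\La=\bigoplus_{i=1}^j(\ZZ_pe_i+\ZZ_pe_i^*)\oplus\La'',\qquad
\La'=\bigoplus_{i=1}^j(\ZZ_pp^{-1}e_i+\ZZ_ppe_i^*)\oplus\La'',
\end{gather}
with $e_i,e_i^*$ isotropic and $(e_i,e_i^*)=1$. The $j$-neighbours of $\La$ form a single orbit under $\Or(\La)$. Let $T_{p,j}$ be the operator that averages a function over $j$-neighbours.

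The spherical Hecke algebra $H_p$ of the split group $\Or(V_0\otimes\QQ_p)$ acts on functions on $\cL_p$. It acts on $\cA^\chi$ by varying the $p$-adic completion of a lattice. By the Satake isomorphism, $H_p$ is generated by $T_{p,1},\dots,T_{p,k}$, and its characters are labelled by multisets $\{\alpha_1^{\pm1},\dots,\alpha_k^{\pm1}\}$ (see \cite{Sat} and \S6.2 of \cite{CL}).

Let $f=\sum b_jq^j\in M_k(\SL_2(\ZZ))$ be a Hecke eigenform with $b_1=1$, possibly the Eisenstein series. Set $b_j:=0$ for $j\notin\ZZ$. For a given $p$ let $\beta$ and $\beta'$ satisfy $\beta+\beta'=b_p$ and $\beta\beta'=p^{k-1}$. Define $\cA^\chi(f)$ to be the subspace of $\cA^\chi$ on which $H_p$ acts, for every $p$, with Satake parameter
\begin{gather}\label{eqn:satake}
\{(p^i/\beta)^{\pm1}\mid 0\leq i\leq k-1\}.
\end{gather}

There are simple local eigenfunctions with this parameter. Let $X$ be a maximal isotropic subspace of $V_0\otimes\QQ_p$, with a Haar measure for which lattices have volume in $p^\ZZ$. Set
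\begin{gather*}
\psi_X(\La):=\beta^{\log_p\operatorname{vol}(\La\cap X)}\qquad(\La\in\cL_p).
\end{gather*}
The stabilizer of $X$ is transitive on $\cL_p$ and acts on $\psi_X$ by a character, so $\psi_X$ is an eigenfunction for $H_p$. On the element that acts on $X$ as $\diag(t_1,\dots,t_k)$ this character takes the value $\prod_i\beta^{-\operatorname{ord}_pt_i}$, and the square root of the modulus of a Borel subgroup is $\prod_i|t_i|^{k-i}$. So the Satake parameter of $\psi_X$ is (\ref{eqn:satake}).

\begin{lem}\label{lem:transfer}
Let $\varphi\in\cA^\chi(f)$. Regard it as a function on $\cL_p$ by fixing the completions of a lattice $\La\in\cL$ at the other primes. Then on any finite subset of $\cL_p$ it agrees with a linear combination of the $\psi_X$.
\end{lem}
\begin{proof}
Suppose that $\sum_ic_i\psi_X(\La_i)=0$ for all $X$. We must show that $\sum_ic_i\varphi(\La_i)=0$. For any eigenfunction $\psi$ with parameter (\ref{eqn:satake}), the mean of $\psi$ over the $\Or(\La_j)$-orbit of $\La_i$ is $\omega_{ij}\psi(\La_j)$, for a constant $\omega_{ij}$ independent of $\psi$. Translates of $\psi_X$ are multiples of functions of the same kind, so averaging the given relation over $\Or(\La_j)$ yields $\sum_ic_i\omega_{ij}=0$.

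View $g\mapsto\varphi(g\La)$ as a vector in the Hilbert space of square-integrable functions on $\Or(V_0\otimes\Af)$ that transform by $\chi$ under $\Or(V_0)$ on the left. Let $\varphi_i$ be its right translate by an element of $\Or(V_0\otimes\QQ_p)$ taking $\La\otimes\ZZ_p$ to $\La_i$. Since $\Or(\La_j)$ acts unitarily and fixes $\varphi_j$, we have $\langle\varphi_i,\varphi_j\rangle=\omega_{ij}\|\varphi\|^2$. So $\sum_ic_i\varphi_i$ is orthogonal to every $\varphi_j$, and is therefore zero. Now evaluate it at the identity.
\end{proof}

If $f$ is the Eisenstein series we may take $\beta=1$, so that $\psi_X=1$. Lemma \ref{lem:transfer} then shows that $\cA^1(f)$ consists of the constant functions, and that $\cA^{\det}(f)=\{0\}$.

\section{Singular Weight Forms}\label{sec:sing}

We now state our results. In the unimodular case, for an eigenform $f=\sum b_jq^j$ as above and $\varphi\in\cA^\chi(f)$, define
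\begin{gather}\label{eqn:Ffphi}
F_{f,\varphi}(Z):=b_0\varphi(\La_0)+\sum_{\lambda\in P}\varphi[\lambda]\sum_{j\geq1}b_j\,\ex(-j(\lambda,Z)).
\end{gather}
The constant term does not depend on $\La_0$, because $\varphi$ is constant if $b_0\neq0$. The coefficients grow polynomially, so the series converges locally uniformly.

\begin{thm}\label{thm:main}
Let $L$ be even unimodular of signature $(2k+2,2)$ with $k>0$, and let $\chi\in\{1,\det\}$. Then the maps $\varphi\mapsto F_{f,\varphi}$ define an isomorphism
\begin{gather*}
\bigoplus_f\cA^\chi(f)\xrightarrow{\ \sim\ }M_k(\Or^+(L),\chi),
\end{gather*}
where $f$ runs over the normalized Hecke eigenforms in $M_k(\SL_2(\ZZ))$.
\end{thm}

\begin{cor}\label{cor:dims}
If $f$ is cuspidal then $\cA^1(f)$ and $\cA^{\det}(f)$ are both one-dimensional. Consequently the dimension formulas (\ref{eqn:dims}) hold.
\end{cor}

For general $V$ we have the following. The group $\SO^+(V)$ is transitive on isotropic planes, so statements (ii) and (iii) apply at every one-dimensional cusp.

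\begin{thm}\label{thm:level}
Let $F$ be a modular form of singular weight $k$ for a congruence subgroup of $\SO^+(V)$. If $n$ is even, assume that its character is trivial, and set $\delta:=(-1)^k\det V$.
\begin{enumerate}
\item[(i)] If $n\geq7$ is odd then $F=0$.
\item[(ii)] If $k$ is even and $\delta$ is not a square then $\Phi F$ is an Eisenstein series.
\item[(iii)] If $k$ is odd then the cuspidal part of $\Phi F$ is a linear combination of $\GL_2^+(\QQ)$-translates of newforms with complex multiplication by $\QQ(\sqrt\delta)$.
\end{enumerate}
\end{thm}

The form $\eta(\tau)^3\eta(7\tau)^3$ illustrates (iii). It is a boundary value of a singular weight product for a lattice of signature $(8,2)$ and determinant $7^5$ (cf. \cite{Sch06}).

\begin{proof}[Proof of Corollary \ref{cor:dims}]
We use the following case of Arthur's multiplicity formula \cite{Art}, which is Theorem 4.0.1 of \cite{Tai} for the definite group $\SO(V_0)$, and is made explicit in \S8.5 of \cite{CL}. Let $\pi$ be an everywhere unramified self-dual cuspidal representation of $\mathrm{PGL}_r$ over $\QQ$, and let $d$ satisfy $rd=2k$. Suppose that the parameter $\pi[d]$ is orthogonal, and has the infinitesimal character $\pm(k-1,\dots,1,0)$ of the trivial representation. Then the functions on $\SO(V_0)\backslash\cL$ on which each $H_p$ acts with the Satake parameter of $\pi[d]$ form a space of dimension $2$. (A parameter with one summand has trivial component group, so there is no sign condition, and Arthur's integer $m_\psi$ is $2$ because that summand has even dimension.) This is the only point at which we rely on the endoscopic classification, and on the stabilization of the twisted trace formula that underlies it.

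Take $\pi$ to be the representation generated by $f$, and $d=k$. The parameter is orthogonal since $\pi$ is symplectic and $k$ is even. Its infinitesimal character consists of the numbers $\pm\frac{k-1}2+\frac{k-1}2-i$ with $0\leq i<k$, as required, and its Satake parameter at $p$ is (\ref{eqn:satake}). So $\cA^1(f)\oplus\cA^{\det}(f)$ has dimension $2$.

Let $\varphi$ be an eigenvector in this space for the spherical Hecke algebra of $\SO(V_0\otimes\QQ_2)$. Since $|\beta|=2^{(k-1)/2}$ by Deligne's theorem \cite{Del}, and $k$ is even, the multiset (\ref{eqn:satake}) does not contain $\pm1$. So the Satake class of $\varphi$ in $\SO_{2k}(\CC)$ is not fixed by the outer automorphism. If $s\in\Or(V_0)$ is a reflection then $\varphi\circ s$ has the conjugate class, and is thus not proportional to $\varphi$. Hence $\varphi+\varphi\circ s\in\cA^1(f)$ and $\varphi-\varphi\circ s\in\cA^{\det}(f)$ are both non-zero. The formulas (\ref{eqn:dims}) now follow from Theorem \ref{thm:main} and the last paragraph of \S\ref{sec:heckeops}.
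\end{proof}

To illustrate, take $k=12$. The Leech lattice is the only member of $\cL$, up to isometry, without an automorphism of determinant $-1$. So $\cA^{\det}$ is a line, and (\ref{eqn:Ffphi}) recovers (\ref{eqn:phi12}). On $\cA^\chi(\Delta)$ the sum over $1$-neighbours at $p=2$ has eigenvalue $-24(2^{12}-1)=-98280$. For $\chi=\det$ this counts the neighbours of the Leech lattice obtained by reflecting it in its $98280$ pairs of minimal vectors. For $\chi=1$ it is one of the eigenvalues computed in \cite{NV}, and its eigenvector gives the new form in signature $(26,2)$.

\subsection{Weil Invariants}\label{sec:weil}

Let $m>0$ be rational and let $M\subset V_0$ be a lattice with $mQ(M)\subset\ZZ$. Let $M^\#$ be its dual for the form $m(\cdot\,,\cdot)$, and equip $D=M^\#/M$ with the quadratic form $mQ$ modulo $\ZZ$. To a function $c$ on $D$ attach the theta series
\begin{gather*}
\theta_c(\tau,\zeta):=\sum_{x\in M^\#}c(x)\,q^{mQ(x)}\,\ex(-m(x,\zeta)).
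\end{gather*}
Each $\phi_m$ in (\ref{eqn:fj}) is of this kind. The map $c\mapsto\theta_c$ is injective, and it transforms the action on Jacobi forms into the Weil representation of $D$. In that representation the standard generators act by multiplication by $\ex(mQ(x))$, and by the unitary Fourier transform times $|D|^{-1/2}\sum_y\ex(-mQ(y))$. We refer to \cite{Sko,Sch09,Str} for this and for the facts below.

The Weil representation is the tensor product of those of the $p$-parts $D_p$. Say that $c$ is {\em invariant at $p$} if $x\mapsto c(x+y)$ is an invariant vector for $D_p$ whenever $y\in D$ has order prime to $p$. When $2k$ is odd we take $4\mid N$, and let $\Gamma(N)$ act by means of the theta multiplier.

\begin{enumerate}
\item[(W1)] If $c$ is invariant at every prime then $\theta_c$ is fixed by $\SL_2(\ZZ)$. Conversely, if $\theta_c$ is fixed by $\Gamma(N)$ and $p\nmid N$, then $c$ is invariant at $p$. Indeed, the factor at $p$ is a representation of some $\SL_2(\ZZ/p^j\ZZ)$. For a suitable multiple $N'$ of $N$ prime to $p$, the group $\Gamma(N')$ surjects onto this group and acts trivially on the other factors.
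\item[(W2)] The indicator function of a {\em Lagrangian} subgroup of $D_p$ is invariant. Such a subgroup is one of order $|D_p|^{1/2}$ on which the quadratic form vanishes.
\item[(W3)] If $p$ is odd and $|D_p|$ is not a square then every invariant vector vanishes at $0$. This is because $\diag(t,t^{-1})$ multiplies the value at $0$ by the Jacobi symbol $\big(\frac t{|D_p|}\big)$.
\item[(W4)] Let $k$ be an integer, let $\operatorname{ord}_pm=1$, and let $D_p=p^{-1}\La/\La$ with $\La\in\cL_p$. Set $\epsilon=1$ if this quadratic space over $\mathbb F_p$ is split, and $\epsilon=-1$ otherwise. Its Gauss sum is $\epsilon p^k$. So by Poisson summation an invariant vector $c$ satisfies
\begin{gather}\label{eqn:poisson}
\sum_{x\in Y^\perp}c(x)=\epsilon p^{k-j}\sum_{x\in Y}c(x)
\end{gather}
for every totally isotropic subspace $Y\subset D_p$ of dimension $j$.
\end{enumerate}

\subsection{Neighbours}\label{sec:nbrs}

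In this subsection $k$ is an integer and $p$ is any prime for which $\cL_p$ is non-empty. The space $V_0\otimes\QQ_p$ need not be split, and $\epsilon$ is as in (W4). Given $b\in\CC$, say that a function $\varphi$ on $\cL_p$ is {\em $b$-balanced} if for every $\La\in\cL_p$ the function
\begin{gather}\label{eqn:balanced}
c(x):=\begin{cases}
b\,\varphi(\La)&\text{if $x=0$,}\\
\varphi(\La_x)&\text{if $x\neq0$ is isotropic,}\\
0&\text{otherwise,}
\end{cases}
\end{gather}
on $p^{-1}\La/\La$ satisfies all the identities (\ref{eqn:poisson}). The three cases are those in which $h(x)$ is $1$, $p$ and $p^2$.

\begin{prop}\label{prop:rec}
Let $\varphi$ be $b$-balanced, let $\La\in\cL_p$, and let $\omega_j$ be the mean of $\varphi$ over the $j$-neighbours of $\La$. Then for $0\leq j\leq k-1$ we have
\begin{gather}\label{eqn:rec}
b\,\omega_j=(1-p^j)\,\omega_{j-1}+(p^j+\epsilon p^{k-1})\,\omega_{j+1}.
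\end{gather}
\end{prop}
The undefined terms, which are $\omega_{-1}$, and $\omega_k$ when $\epsilon=-1$, occur with coefficient zero.
\begin{proof}
After averaging over $\Or(\La)$ we may assume that $\varphi$ takes the value $\omega_i$ at every $i$-neighbour of $\La$. Let $\La'$ be as in (\ref{eqn:nbr}). We apply (\ref{eqn:poisson}) to $\La'$ and the subspace $Y$ spanned by the classes of $e_1^*,\dots,e_j^*$. Note that $Y^\perp=Y\oplus p^{-1}\La''/\La''$.

If $x\in Y$ is non-zero, a change of basis in $\GL_j(\ZZ_p)$ makes $x=e_j^*$. Then (\ref{eqn:Lx}) shows that $\La'_x$ is a $(j-1)$-neighbour of $\La$.

If $x\in Y^\perp\setminus Y$ is isotropic then by Hensel's lemma it has a representative $e^*+w/p$, with $e^*$ in the $\ZZ_p$-span of the $e_i^*$, and $w\in\La''$ primitive and isotropic. Choose an isotropic $w^*\in\La''$ with $(w,w^*)=1$. The isometry $E(pe^*,w^*)$ preserves both $\La$ and $\La'$, and maps $w/p$ to $e^*+w/p$. So we may assume that $x=w/p$, and then (\ref{eqn:Lx}) shows that $\La'_x$ is a $(j+1)$-neighbour of $\La$.

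Set $r=k-j\geq1$. The space $Y^\perp/Y$ has $(p^r-\epsilon)(p^{r-1}+\epsilon)$ non-zero isotropic vectors. So (\ref{eqn:poisson}) reads
\begin{gather*}
p^j(p^r-\epsilon)(p^{r-1}+\epsilon)\,\omega_{j+1}=(\epsilon p^r-1)\big(b\,\omega_j+(p^j-1)\,\omega_{j-1}\big).
\end{gather*}
Division by $\epsilon(p^r-\epsilon)$ gives (\ref{eqn:rec}).
\end{proof}

\begin{cor}\label{cor:rec}
Let $\varphi$ be $b$-balanced and non-zero. If $\epsilon=1$ then $\varphi$ is an eigenfunction for $H_p$, with eigenvalues that depend only on $b$. If $\epsilon=-1$ then $b=p^i-p^{k-1-i}$ for some $0\leq i\leq k-1$.
\end{cor}
\begin{proof}
If $\epsilon=1$ then (\ref{eqn:rec}) expresses $\omega_j=(T_{p,j}\varphi)(\La)$, for $1\leq j\leq k$, as $\omega_0=\varphi(\La)$ times a polynomial in $b$. The $T_{p,j}$ generate $H_p$.

If $\epsilon=-1$ choose $\La$ with $\varphi(\La)\neq0$. Then $b$ is an eigenvalue of the operator on $\CC^k$ given by the right hand side of (\ref{eqn:rec}). The vectors $\xi_i=(p^{-ij})_{0\leq j<k}$, for $0\leq i<k$, form a basis, and the operator maps $\xi_i$ to $(p^i-p^{k-1-i})\xi_i+(p^{-i}-p^i)\xi_{i-1}$. So it is triangular, with the stated eigenvalues.
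\end{proof}

\subsection{Lagrangian Averages}\label{sec:lag}

We return to the notation of \S\ref{sec:heckeops}. The next result is the reason that the series (\ref{eqn:Ffphi}) are modular.

\begin{prop}\label{prop:lag}
Let $\La\in\cL_p$ and $r\geq0$, and equip $p^{-r}\La/\La$ with the form $p^rQ$. Then for any maximal isotropic $X$ the function
\begin{gather*}
x\mapsto b_{p^r/h(x)}\,\psi_X(\La_x)
\end{gather*}
on $p^{-r}\La/\La$ is a linear combination of indicator functions of Lagrangian subgroups.
\end{prop}
\begin{proof}
Choose coordinates in which $\La=\ZZ_p^k\oplus\ZZ_p^k$ and $Q(x_1,x_2)=x_1\cdot x_2$, and $X$ is given by $x_2=0$. Scale $\psi_X$ so that $\psi_X(\La)=1$. For $x=(x_1,x_2)$ write $h(x)=p^t$, and let $p^d$ be the order of $x_2$ modulo $\ZZ_p^k$. Then $d\leq t$.

We first compute $\psi_X(\La_x)$. In (\ref{eqn:Lx}) the vector $\mu-sx$ lies in $X$ just when $\mu_2=sx_2$, and this requires $p^d\mid s$. In that case $(x,\mu)-sQ(x)=x_2\cdot\mu_1$. So
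\begin{gather*}
\La_x\cap X=X_0+\ZZ_pp^dx_1,\qquad X_0:=\{\mu_1\in\ZZ_p^k\mid x_2\cdot\mu_1\in\ZZ_p\}.
\end{gather*}
The index of $X_0$ in $\ZZ_p^k$ is $p^d$, and the order of $p^dx_1$ modulo $X_0$ is $p^{t-d}$. Hence
\begin{gather}\label{eqn:psival}
\psi_X(\La_x)=\beta^{t-2d}.
\end{gather}

For $0\leq i\leq r$, and $B$ an alternating $k\times k$ matrix over $\ZZ_p$, define
\begin{gather*}
J_{i,B}:=\{x\in p^{-r}\La/\La\mid p^ix_2\in\ZZ_p^k,\ \ p^rx_1\equiv B(p^ix_2)\bmod p^i\}.
\end{gather*}
This subgroup has order $p^{ik}p^{(r-i)k}=p^{rk}$, and $p^rQ(x)=p^{-i}(p^rx_1)\cdot(p^ix_2)$ is integral on it. So it is Lagrangian. Let $\nu_i$ be the average of its indicator function over all $B$. We claim that
\begin{gather}\label{eqn:nu}
\nu_i(x)=\begin{cases}p^{-d(k-1)}&\text{if $d\leq i\leq r-t+d$,}\\0&\text{otherwise.}\end{cases}
\end{gather}
This is immediate if $d>i$. If $d=0$ we may take $x_2=0$, and then $x\in J_{i,B}$ just when $t\leq r-i$. Suppose that $0<d\leq i$, and write $x_2=p^{-d}w$ with $w$ primitive. The map $B\mapsto Bw$ is onto $\{y\in\ZZ_p^k\mid y\cdot w=0\}$. So $B(p^ix_2)$ is equidistributed over the $p^{d(k-1)}$ classes $y$ modulo $p^i$ such that $p^{i-d}\mid y$ and $p^i\mid y\cdot w$. For $y=p^rx_1$ these conditions say that $p^{r-i+d}x_1$ and $p^{r-i+d}Q(x)$ are integral. As $p^{r-i+d}x_2$ is integral in any case, they are equivalent to $t\leq r-i+d$. This proves (\ref{eqn:nu}).

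Using $\beta\beta'=p^{k-1}$ and (\ref{eqn:psival}) we conclude that
\begin{gather*}
\sum_{i=0}^r\beta^{r-i}\beta'^{\,i}\,\nu_i(x)
=\beta^{t-2d}\sum_{l=0}^{r-t}\beta^{r-t-l}\beta'^{\,l}
=\psi_X(\La_x)\,b_{p^{r-t}},
\end{gather*}
where all three expressions vanish if $t>r$.
\end{proof}

Taking $r=1$ and applying (W2) and (W4), we see that $\psi_X$ is $b_p$-balanced. So the eigenvalues that Corollary \ref{cor:rec} attaches to $b=b_p$ are those with Satake parameter (\ref{eqn:satake}).

\subsection{Proof of the Main Result}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first show that $F=F_{f,\varphi}$ is modular for $\varphi\in\cA^\chi(f)$. Extend $F$ to $\mathcal D$ by homogeneity. It is invariant under the translations $E(u,\lambda)$ for $\lambda\in K$, and it transforms by $\chi$ under $\Or^+(K)$ by Lemma \ref{lem:frames}.

Let $\gamma$ be a frame for $\La\in\cL$, and consider the Fourier--Jacobi expansion of $F\circ\gamma$. Its coefficient $\phi_0$ is $\varphi[\gamma\rho]f$. For $m\geq1$, (\ref{eqn:fj}) and (\ref{eqn:vx}) give $\phi_m=\theta_c$, where
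\begin{gather}\label{eqn:cm}
c(x)=b_{m/h(x)}\,\varphi(\La_x)\qquad(x\in D=m^{-1}\La/\La).
\end{gather}
Let $p^r$ exactly divide $m$, and fix $y\in D$ of order prime to $p$. As $x$ runs over $D_p$ the lattice $\La_{x+y}$ changes only at $p$, and the integer $h(x+y)$ changes only in its $p$-part. The $b_j$ are multiplicative. So by Lemma \ref{lem:transfer} the function $x\mapsto c(x+y)$ is a linear combination of the functions in Proposition \ref{prop:lag}. The Lagrangian subgroups of $D_p$ are the same for $mQ$ as for $p^rQ$, so $c$ is invariant at $p$ by (W2).

By (W1) every $\phi_m$ is fixed by $\SL_2(\ZZ)$. Thus $F\circ\gamma$ is invariant under the Jacobi copy of $\SL_2(\ZZ)$, and in particular $F$ is invariant under $E(u^*,\gamma\rho)$. By Lemma \ref{lem:frames} the vectors $\gamma\rho$ exhaust $P$, and $P$ spans $K$ since it contains $\rho$ and the $v(\mu)$ for $\mu\in\La_0$. So $F$ is invariant under $E(u^*,\lambda)$ for all $\lambda\in K$. The group $\Or^+(L)$ is generated by $\Or^+(K)$ together with the $E(u,\lambda)$ and $E(u^*,\lambda)$ for $\lambda\in K$ (see Proposition 3.3 of \cite{GHS}). Hence $F\in M_k(\Or^+(L),\chi)$.

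We have $\Phi(F_{f,\varphi}\circ\gamma)=\varphi(\La)f$, and the eigenforms are linearly independent. So the map in the theorem is injective.

For surjectivity let $F\in M_k(\Or^+(L),\chi)$. If $\gamma$ is a frame for $\La$ then $\Phi(F\circ\gamma)$ belongs to $M_k(\SL_2(\ZZ))$ by (\ref{eqn:bdry}). So by Lemma \ref{lem:frames} we may write
\begin{gather*}
\Phi(F\circ\gamma)=\sum_f\varphi_f(\La)\,f
\end{gather*}
with $\varphi_f\in\cA^\chi$. By (\ref{eqn:fourier}) these boundary values contain every Fourier coefficient of $F$. It remains to show that $\varphi_f\in\cA^\chi(f)$.

Fix $p$, and let $j$ be a positive integer prime to $p$. Write $b_j(f)$ for the coefficients of $f$. The coefficient $\phi_{pj}$ of $F\circ\gamma$ is a theta series $\theta_c$ which is fixed by $\SL_2(\ZZ)$. By (\ref{eqn:vx}) the restriction of $c$ to $D_p=p^{-1}\La/\La$ is
\begin{gather*}
x\mapsto\sum_fb_j(f)\,b_{p/h(x)}(f)\,\varphi_f(\La_x).
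\end{gather*}
It satisfies the identities (\ref{eqn:poisson}) by (W1) and (W4), and these do not depend on $j$. The sequences $(b_j(f))_{p\nmid j}$ are linearly independent by Lemma \ref{lem:hecke}. So each function $x\mapsto b_{p/h(x)}(f)\varphi_f(\La_x)$ satisfies (\ref{eqn:poisson}), for every $\La\in\cL$. In other words $\varphi_f$ is $b_p(f)$-balanced as a function of the $p$-adic completion. By Corollary \ref{cor:rec} and the last paragraph of \S\ref{sec:lag}, $H_p$ acts on $\varphi_f$ with Satake parameter (\ref{eqn:satake}). This holds for every $p$, so $\varphi_f\in\cA^\chi(f)$ and $F=\sum_fF_{f,\varphi_f}$.
\end{proof}

\subsection{Arbitrary Level}\label{sec:level}

Now let $V$ be arbitrary, and fix an even lattice $\La\subset V_0$.

\begin{proof}[Proof of Theorem \ref{thm:level}(i)]
Choose a multiple $N$ of $4\det\La$ such that $F$ is invariant under $E(u,\lambda)$ for $\lambda\in NK^\La$, and under $E(\rho,x)$ for $x\in N\La$. We may also assume that $\Gamma(N)$, in either copy of $\SL_2$, multiplies $F$ by a character.

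Suppose that $a(m\rho^*)\neq0$ for some $m>0$. Then $a(mv(x))\neq0$ for all $x\in N\La$. So the Fourier--Jacobi expansion has a non-zero coefficient of positive index, and so does the expansion obtained by exchanging $\rho$ and $\rho^*$. These coefficients are theta series, and are therefore fixed by congruence subgroups. After enlarging $N$, both characters are thus trivial. In particular $\Phi F$ is a modular form for $\Gamma(N)$.

Let $p\nmid N$, and let $m$ be such that $r=\operatorname{ord}_pm$ is odd and positive. Then $\phi_m=\theta_c$, where $c(x)=a(mv(x))$ and $M=N'\La$ for a suitable multiple $N'$ of $N$ prime to $p$. The group $D_p$ has order $p^{2kr}$, which is not a square. So $a(m\rho^*)=c(0)=0$ by (W1) and (W3). The exponents in $\Phi F$ have denominators prime to every such $p$. It follows that they lie in finitely many square classes.

Consider the span of the $\Phi F$, as $F$ runs over all forms of weight $k$ for all congruence subgroups. Each of its elements is a congruence form supported on finitely many square classes, and by (\ref{eqn:bdry}) it is stable under $\GL_2^+(\QQ)$. If it is non-zero then, by rescaling and projecting with diamond operators, it contains a non-zero form for some $\Gamma_0(4N)$ with Dirichlet character. Vign\'eras' theorem \cite{Vig} states that a non-zero holomorphic form of half-integral weight of this kind, supported on finitely many square classes, has weight $\frac12$ or $\frac32$. Since $k\geq\frac52$ the span is zero. Finally, $\SO^+(V_1)$ is transitive on the rational isotropic rays in $\overline C$, so all the coefficients in (\ref{eqn:fourier}) vanish.
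\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:level}(ii) and (iii)]
In both cases $\delta$ is not a square. Let $\cK=\prod_p\cK_p<\SO(V\otimes\Af)$ be the principal congruence subgroup of level $N$ for $L^\La$. Take $N$ divisible by $2\det\La$, and such that $F$ is invariant under $\SO^+(V)\cap\cK$. For $g=\gamma\kappa$, with $\gamma\in\SO^+(V)$ and $\kappa\in\cK$, set $F_g:=F\circ\gamma^{-1}$. Set $F_g:=0$ for all other $g\in\SO(V\otimes\Af)$. The Fourier coefficients $a_g$ of the $F_g$ satisfy
\begin{gather}\label{eqn:equiv}
a_{\gamma g\kappa}(\gamma\lambda)=a_g(\lambda)\qquad(\gamma\in\SO^+(V_1),\ \kappa\in\cK).
\end{gather}
So $a_g(m\rho^*)$ is unchanged when $g$ is multiplied on the left by $E(\rho^*,y)$ with $y\in V_0$. By density the same holds for $y\in V_0\otimes\Af$.

Let $\cE$ be the finite-dimensional space of adelic elliptic modular forms of weight $k$ and level $N$. Its elements are the families $\mathbf f=(f_g)$ of holomorphic modular forms, indexed by $g\in\GL_2(\Af)$, such that
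$f_{\gamma g\kappa}(\gamma\sigma)=(c\sigma+d)^kf_g(\sigma)$
for $\gamma=\left(\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right)\in\GL_2^+(\QQ)$ and $\kappa\equiv1\bmod N$ in $\GL_2(\widehat\ZZ)$. Write $w(\mathbf f,g)$ for the coefficient of $\ex(\sigma)$ in $f_g$.

Let $p\nmid N$, and let a subscript $p$ indicate an element placed at $p$. Let $T_p$ be $\frac1p$ times the Hecke operator on $\cE$ attached to the double coset of $\diag(p,1)_p$. The usual coset representatives give
\begin{gather}\label{eqn:Tp}
w(T_p\mathbf f,g)=w(\mathbf f,g\diag(p,1)_p)\qquad\text{when }g_p=1.
\end{gather}
The eigenvalues of $T_p$ on cusp forms are, up to roots of unity, the $p$-th coefficients of newforms. By Lemma \ref{lem:hecke} the functionals $w(\,\cdot\,,g)$ with $g_p=1$ span the dual of $\cE$.

For $s\in\SO(V_0\otimes\QQ_p)$ the family $(\Phi F_{gs})_{g\in\GL_2(\Af)}$ belongs to $\cE$ by (\ref{eqn:bdry}). It depends only on the lattice $\La'=s(\La\otimes\ZZ_p)$, and we denote it by $\Psi(\La')$. This defines $\Psi:\cL_p\to\cE$. The element $\mathbf f^0=\Psi(\La\otimes\ZZ_p)$ does not depend on $p$, and its component at $g=1$ is $\Phi F$.

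Fix $s$, and fix $g\in\GL_2(\Af)$ with $g_p=1$. The level of $F_{gs}$ at $p$ is the full stabilizer of $L^{\La'}$. So its Fourier--Jacobi coefficient of index $p$ is a theta series $\theta_c$ with $M\otimes\ZZ_p=\La'$, and $c$ is invariant at $p$ by (W1). We take $M$ so small at the other primes that $g^{-1}E(\rho,x)g$ lies in $\cK$ away from $p$, for all $x\in p^{-1}M$. These $x$ represent the classes in $D_p=p^{-1}\La'/\La'$. By Lemma \ref{lem:iwasawa} we have, at $p$,
\begin{gather*}
E(\rho,x)^{-1}s\in E(\rho^*,y)\,A(h(x))\,s'\,\cK_p,
\end{gather*}
where $s'\in\SO(V_0\otimes\QQ_p)$ maps $\La\otimes\ZZ_p$ to $\La'_x$. Applying (\ref{eqn:equiv}) first with $\gamma=E(\rho,x)^{-1}$ and then with $\gamma=A(p)^{-1}$, we find
\begin{gather*}
c(x)=a_{gs}(pv(x))=a_{gA(h(x))_ps'}(p\rho^*)=w\big(\Psi(\La'_x),\,g'\diag(p/h(x),1)_p\big),
\end{gather*}
where $g'$ is the part of $\diag(p,1)g$ away from $p$. By (\ref{eqn:Tp}) this is $w(T_p\Psi(\La'),g')$ for $x=0$, and it is $w(\Psi(\La'_x),g')$ for non-zero isotropic $x$. It vanishes for other $x$ since $c$ is invariant. Now $g'$ is an arbitrary element with trivial component at $p$. So by (W4), if $\ell$ is any linear functional on $\cE$ with $\ell\circ T_p=b\,\ell$, then $\ell\circ\Psi$ is $b$-balanced.

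Suppose that $\mathbf f^0$ has a non-zero component in a cuspidal representation $\pi$. Choose $\ell$ to factor through the projection to $\pi$, with $\ell(\mathbf f^0)\neq0$. Let $p\geq7$ be a prime, not dividing $N$, that is inert in $\QQ(\sqrt\delta)$. Then $\epsilon=-1$, so by Corollary \ref{cor:rec} the eigenvalue of $T_p$ on $\pi$ is $b=p^i-p^{k-1-i}$ for some $i$. If $2i\neq k-1$ then
\begin{gather*}
|b|\geq p^{(k-1)/2}\big(p^{1/2}-p^{-1/2}\big)>2p^{(k-1)/2},
\end{gather*}
contrary to Deligne's bound \cite{Del}. So $k$ is odd, which proves (ii). Moreover $b=0$ for all but finitely many inert primes. By strong multiplicity one $\pi$ is isomorphic to its twist by the character of $\QQ(\sqrt\delta)$, which proves (iii).
\end{proof}

\end{document}
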